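\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}

\title{Sampling Colorings Beyond Uniqueness\\ on Random Regular Graphs and Related Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
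We study how to sample proper $q$-colorings when $q$ is far below the degree $d$. In this regime total influence is unbounded already on trees, and the Glauber dynamics need not be irreducible. For every sufficiently large constant $d$, we give polynomial-time algorithms for approximate counting and sampling on two classes of graphs:
\begin{itemize}
\item Random $d$-regular graphs, for $q\ge 800\,d/\ln d$. To our knowledge, all earlier polynomial-time samplers need more than $d$ colors. The new bound is within a constant factor of the reconstruction threshold and of the chromatic number.
\item All graphs of maximum degree at most $d$, girth at least $5$ and least adjacency eigenvalue at least $-d^{1-\eta}$, for $q\ge (360/\eta)\,d/\ln d$.
\end{itemize}
The proof builds a relaxed model whose spectral independence follows from the least eigenvalue, and then removes the relaxation exactly by smoothing out its rare defects.
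\end{abstract}

\section{Introduction}

Sampling a uniformly random proper $q$-coloring is one of the oldest test problems for Markov chain Monte Carlo methods~\cite{Jer95}. For graphs of maximum degree $d$, the natural worst-case barrier is the uniqueness threshold $q=d+1$ of the $d$-regular tree~\cite{Jon02}. For even $q$ with $4\le q<d$, approximate counting is NP-hard even on triangle-free graphs~\cite{GSV15}.

Typical graphs are expected to be much easier. A random $d$-regular graph has chromatic number about $d/(2\ln d)$~\cite{FL92}. The predicted barrier for sampling is the \emph{reconstruction threshold} $q\approx d/\ln d$~\cite{Sly09,BVVW11}, near which the set of colorings of a sparse random graph shatters~\cite{ACO08}. Nevertheless, a long line of sampling algorithms for random graphs has stopped at $q\approx d$~\cite{DFFV06,MS10,Eft16,EHSV18,BGGSVY20,LY26}.

One reason is that most proofs of \emph{spectral independence}~\cite{ALO20} bound the total influence, and on a tree with $q<d$ the total influence diverges. Chen, Yang, Yin and Zhang~\cite{CYYZ24} asked how spectral independence can be proved in such a situation. They answered this for the hardcore model on trees, past the known lower bound on its reconstruction threshold, and for the monomer-dimer model on graphs of large girth. Their conjecture for the monomer-dimer model has since been proved~\cite{CCZ26}, and the hardcore model has been taken beyond uniqueness on random regular graphs~\cite{CCCYZ25}.

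Colorings present a second difficulty. When $q<d$, a coloring can be \emph{frozen}, with every vertex seeing all other colors on its neighbors. A pinning can also leave an arbitrary instance with very short lists. So an argument that treats all configurations or all pinnings alike cannot succeed. This leads to the following question:

\vspace{1ex}
{\centering\it Can colorings be sampled in polynomial time below the uniqueness threshold,\\ on the scale of the reconstruction threshold?\par}
\vspace{1ex}

We show that they can. Say that $q$-colorings are \emph{tractable} on a class of graphs if there are two randomized algorithms with the following behavior. Given an $n$-vertex graph from the class and $\eps\in(0,1/2)$, both run in time $\mathrm{poly}(n,1/\eps)$. The first estimates the number of proper $q$-colorings within a factor $1\pm\eps$ with probability at least $3/4$. The output of the second is within total variation distance $\eps$ of a uniformly random proper $q$-coloring.

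\paragraph{Random regular graphs.}
Our main application is the following.

\begin{theorem}\label{thm:random}
There is $d_0$ such that for all fixed $d\ge d_0$ and $q\ge 800\,d/\ln d$, $q$-colorings are tractable on a class of graphs that contains a uniformly random $d$-regular $n$-vertex graph with probability $1-o_n(1)$.
\end{theorem}

The number of colors is optimal up to a constant factor, since with fewer than about $d/(2\ln d)$ colors there is no coloring at all.

\paragraph{Graphs with a bounded least eigenvalue.}
Randomness enters only through two properties that can be checked in polynomial time. For $\eta\in(0,1/2]$, let $\cG(d,\eta)$ be the class of simple graphs $G$ of maximum degree at most $d$ such that
\begin{enumerate}
\item[(G1)] every vertex lies on at most one cycle of length at most $4$;
\item[(G2)] the adjacency matrix satisfies $\lambda_{\min}(A_G)\ge -d^{1-\eta}$.
\end{enumerate}

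\begin{theorem}\label{thm:main}
For every $\eta\in(0,1/2]$ there is $d_0(\eta)$ such that for all fixed $d\ge d_0(\eta)$ and
\[
q\ge \frac{360}{\eta}\cdot\frac{d}{\ln d},
\]
$q$-colorings are tractable on $\cG(d,\eta)$.
\end{theorem}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:algorithms}. Theorem~\ref{thm:random} is the case $\eta=0.45$. Indeed, with high probability a random $d$-regular graph has no two intersecting cycles of length at most $4$, and by Friedman's theorem~\cite{Fri08} it has $\lambda_{\min}\ge-2\sqrt{d}\ge-d^{0.55}$ for large $d$.

The proof has three steps.
\begin{enumerate}
\item \emph{Relaxation.} We allow a vertex to stay blank, but only when it is short of colors. This removes frozen configurations. The weight of a blank depends on a slack that can only grow as neighbors are fixed. With this monotonicity, (G2) yields spectral gaps for the relaxed model.
\item \emph{Smoothing.} Blanks are very rare under \emph{every} boundary condition, but a large graph still contains linearly many of them. We replace the constraint ``no blank'' by a uniformly tiny potential, without changing the partition function. The spectral gaps survive this perturbation. This gives marginals and counting.
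\item \emph{Peeling.} Pinning vertices one by one can leave the class of instances that we handle. We stay inside it by revealing the colors in batches and withholding a small fraction of each color class. This gives sampling.
\end{enumerate}

We do not reach the predicted constant $1$ in front of $d/\ln d$, and we do not treat $G(n,d/n)$, whose degrees are unbounded. The exponent of the running time depends on $d$.

\subsection{Related work}

\paragraph{Colorings of sparse graphs.}
On $G(n,d/n)$, Efthymiou~\cite{Eft16} gave a sampler with vanishing error for $q\ge(1+\eps)d$, and Li and Yang~\cite{LY26} recently proved rapid mixing in that range. For random regular graphs in the uniqueness regime, see~\cite{BGGSVY20}. Rapid mixing is known for $q\ge d+3$ at large girth~\cite{CLMM23}, and for $q\ge(1+\eps)d$ at girth $5$ and large $d$~\cite{CL26}. Results with $q<d$ are known for classes with special structure, such as planar graphs~\cite{HVV15} and random regular bipartite graphs with $q$ much smaller than $\sqrt d$~\cite{JKP20}.

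\paragraph{Spectral independence beyond total influence.}
The approximate inverse of~\cite{CYYZ24} reduces spectral independence to the positivity of a sparse matrix. The closest result to ours is that of Chen, Chen, Chen, Yin and Zhang~\cite{CCCYZ25}, who control the hardcore model by $\lambda_{\min}(A_G)$. We use their criterion (Proposition~\ref{prop:criterion}). It has a short proof by a Bochner identity~\cite{GJMPPS26}, following~\cite{BCDP06,KKO13}. Bochner arguments for colorings appear in~\cite{CL26,Haq26,Yan26}. In particular, bounding the same-color terms by the least eigenvalue, as in Section~\ref{sec:inner}, is the idea that Haqi~\cite{Haq26} used for line graphs. Hiding a random set of vertices is the down step of the field dynamics~\cite{CFYZ21}.

\paragraph{Local lemma techniques.}
The estimate on list sizes in Section~\ref{sec:defects} adapts Molloy's argument for triangle-free graphs~\cite{Mol19}. Expansions over well-separated bad events go back to Alon's $2$-trees~\cite{Alo91}; see~\cite{LWYZZ26} for a recent counting version over product measures. Truncating a cluster expansion follows~\cite{HPR20}. Freezing the neighbors of endangered vertices and finishing on small components follows~\cite{Bec91,JPV21}.

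\section{Preliminaries}

\subsection{Notations and conventions}

We fix $\eta$ and assume that $d$ is large in terms of $\eta$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $d\to\infty$ and are uniform in all other data. The constants in $O_d(\cdot)$ may depend on $d$. We ignore the routine rounding of real numbers.

We write $N(v)$ for the set of neighbors of $v$ and $B_r(U)$ for the set of vertices within distance $r$ of $U$, so $|B_r(v)|\le d^{r+1}$. The graph $G^r$ joins vertices at distance at most $r$. In a graph of maximum degree $D$, at most $(\e D)^k$ connected $k$-sets contain a given vertex. By eigenvalue interlacing, $\cG(d,\eta)$ is closed under taking induced subgraphs.

\subsection{Markov chains and spectral gaps}

A reversible continuous-time chain with stationary law $\pi$ and spectral gap $c$ is within total variation distance $\eps$ of $\pi$ after time $c^{-1}\ln(1/(\eps\pi_{\min}))$. If the chain is irreducible and its generator $-\cL$ satisfies $\|\cL f\|^2\ge c\langle f,\cL f\rangle$ for all $f$, then its gap is at least $c$, by the spectral theorem.

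Let $W$ be a positive weight on a downward closed family of sets. For a member $\tau$ and distinct $x,y\notin\tau$, put
\[
r_x=\frac{W(\tau+x)}{W(\tau)},\qquad r_{xy}=\frac{W(\tau+x+y)}{W(\tau)},
\]
where sets outside the family have weight $0$. The \emph{birth-death chain} adds $x$ at rate $r_x$ and deletes each present element at rate $1$. It is reversible for the law proportional to $W$.

\begin{proposition}[{\cite[Theorem 1.9]{CCCYZ25}, \cite[Theorem 1.2]{GJMPPS26}}]\label{prop:criterion}
Let $c\in(0,1)$. Suppose that for every $\tau$ and every real vector $g$,
\begin{equation}\label{eq:criterion}
\sum_{x\ne y}r_{xy}g_xg_y-\Big(\sum_x r_xg_x\Big)^2\le(1-c)\sum_x r_xg_x^2 .
\end{equation}
Then the birth-death chain has spectral gap at least $c$. That is,
$\Var f\le c^{-1}\,\E\sum_{x\in\tau}(f(\tau)-f(\tau-x))^2$ for all $f$.
\end{proposition}

\subsection{Polymer models}

Consider a finite set of polymers with real weights $z_\gamma$ and a reflexive symmetric incompatibility relation $\not\sim$. For a family $\mathcal P$ of polymers, let $\Xi(\mathcal P)$ be the sum of $\prod z_\gamma$ over its pairwise compatible subfamilies.

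\begin{proposition}[\cite{KP86}]\label{prop:KP}
Suppose that $a,g\ge0$ satisfy $\sum_{\gamma'\not\sim\gamma}|z_{\gamma'}|\e^{a(\gamma')+g(\gamma')}\le a(\gamma)$ for all $\gamma$. Then $\Xi(\mathcal P)>0$ for every $\mathcal P$, and $\ln\Xi(\mathcal P)=\sum_{\mathcal K\subseteq\mathcal P}\Phi(\mathcal K)$, where $\Phi(\mathcal K)$ does not depend on $\mathcal P$ and vanishes unless $\mathcal K$ is connected under $\not\sim$. Moreover, for every $\gamma$,
\[
\sum_{\mathcal K:\ \gamma\not\sim\gamma'\text{ for some }\gamma'\in\mathcal K}|\Phi(\mathcal K)|\exp\Big(\sum_{\gamma'\in\mathcal K}g(\gamma')\Big)\le a(\gamma).
\]
\end{proposition}

\section{Method of relaxation and smoothing}\label{sec:method}

The following parameters are used throughout:
\[
\zeta=\frac{\eta}{30}\le\frac1{60},\qquad \ell=d^{1-4\zeta},\qquad p=d^{-5\zeta},\qquad b=d^{1-24\zeta},\qquad \delta=\e^{-\sqrt d}.
\]
The sampler will need weighted lists, so we work with them from the start.

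\begin{definition}[admissible instance]\label{def:admissible}
An \emph{admissible instance} consists of a graph $H\in\cG(d,\eta)$ with vertex set $V$, lists of colors $\cC_v$, and weights $a_{v,c}\in[d^{-\zeta},1]$ for $c\in\cC_v$, such that
\[
d^{1-\zeta}\le|\cC_v|\le4d\quad\text{and}\quad \deg_H(v)\le\zeta\,|\cC_v|\ln d\qquad\text{for all }v\in V.
\]
Its Gibbs distribution $\mu$ gives a proper list coloring $\sigma$ probability proportional to $\prod_v a_{v,\sigma_v}$.
\end{definition}

\begin{theorem}\label{thm:marginal}
Every admissible instance on at most $n$ vertices has a proper list coloring. Each marginal $\mu(\sigma_v=c)$ is at most $1/2$, and it can be estimated within additive error $\eps$, with failure probability at most $\eps$, in time $(n/\eps)^{O_d(1)}$.
\end{theorem}

\subsection{The relaxed model}

A \emph{configuration} is a pair $(\sigma,S)$ with $S\subseteq V$ and $\sigma_v\in\cC_v\cup\{*\}$. We require that adjacent vertices share no value other than $*$, and that $\sigma_v=*$ only if $v\in S$. Vertices in $S$ are \emph{open} and the others are \emph{closed}. A vertex with $\sigma_v=*$ is \emph{blank}, and $*$ is not counted as a color. The \emph{state} of $v$ is $(\sigma_v,\one[v\in S])$.

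Let $\tau$ be the restriction of $\sigma$ to the closed vertices, and define
\[
L_v=\cC_v\setminus\tau(N(v)),\qquad A_v=\cC_v\setminus\sigma(N(v)),\qquad n_v=|N(v)\cap S|,\qquad y_v=|L_v|-n_v.
\]
The \emph{slack} $y_v$ depends only on $\tau$, and $|A_v|-n_v\le y_v\le|A_v|$. The weight of a blank is given by the nonincreasing function
\[
\varphi(y)=\begin{cases} b & y\le\ell,\\ b\,\big(1-(y/\ell-1)^2\big)^2 & \ell\le y\le2\ell,\\ 0 & y\ge2\ell.\end{cases}
\]

\begin{definition}[relaxed model]
The \emph{relaxed model} $\nu$ gives a configuration probability proportional to
\[
w(\sigma,S)=p^{|S|}\prod_{v:\,\sigma_v\ne*}a_{v,\sigma_v}\prod_{v:\,\sigma_v=*}\varphi(y_v).
\]
\end{definition}

Three facts follow from the definition.
\begin{enumerate}
\item[(R1)] The total weight $Z_v=\varphi(y_v)+\sum_{c\in A_v}a_{v,c}$ of the values available to an open vertex lies in $[b,5d]$. Indeed, either $\varphi(y_v)=b$ or $|A_v|\ge\ell\ge d^\zeta b$. In particular, every proper partial coloring $\tau$ extends greedily to a configuration of positive weight.
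\item[(R2)] Closing an open vertex $u$ with $\sigma_u\ne*$ increases the slack of a neighbor $v$ by $\one[\sigma_u\notin L_v]$. So it never increases the weight of a blank.
\item[(R3)] Let $\mu^*$ be $\nu$ conditioned on having no blank vertex. Under $\mu^*$, the coloring $\sigma$ has law $\mu$.
\end{enumerate}

\begin{definition}[small potential]
A \emph{potential} is a sum $\Psi=\sum_{D\subseteq V}\psi_D$, where $\psi_D$ is a function of the states in $D$. Put $J_{uv}=\sum_{D\ni u,v}\|\psi_D\|_\infty$, allowing $u=v$. The potential is \emph{small} if $\sum_vJ_{uv}\le d^{-10}$ for every $u$. We write $\nu^\Psi$ for the law proportional to $w\e^\Psi$.
\end{definition}

Let $W(\tau)$ be the total weight $w\e^\Psi$ of the configurations with closed part $\tau$, and let $\pi_\tau$ be the law of $\sigma$ under $\nu^\Psi$ given $\tau$. We identify $\tau$ with the set of pairs $(v,\tau_v)$. By (R1), $W$ is a positive weight on a downward closed family. We write $\Var_v$ for the variance under $\pi_\tau$ given all values except $\sigma_v$.

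The method rests on the following three lemmas. The first gives spectral gaps, with no assumption that $\tau$ is typical.

\begin{lemma}\label{lem:gaps}
Let $\Psi$ be a small potential.
\begin{enumerate}
\item[(a)] For every $\tau$ and $f$, \ $\Var_{\pi_\tau}f\le(1+o(p))\sum_{v\in S}\E_{\pi_\tau}\Var_vf$.
\item[(b)] The weight $W$ satisfies~\eqref{eq:criterion} with $c=3/4$.
\end{enumerate}
\end{lemma}

The second says that blanks are rare under every boundary condition. Let $\cF_U$ be the $\sigma$-algebra generated by the states outside $B_2(U)$. Define
\[
\alpha_v=\tfrac13|\cC_v|\exp\big(-2\deg_H(v)/|\cC_v|\big)\ge4\ell,\qquad \cB_v=\{|A_v|<\alpha_v\}\cup\{n_v>\ell\}.
\]
Outside $\cB_v$ we have $y_v\ge3\ell$, so $v$ is not blank.

\begin{lemma}\label{lem:defects}
For every vertex $v$, \ $\nu(\cB_v\mid\cF_v)\le\delta/2$.
\end{lemma}

The third turns rare local constraints into a small potential.

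\begin{lemma}\label{lem:smoothing}
For each $v$, let $\chi_v\in[0,1]$ be a function of the state of $v$ with $\E_\nu[\chi_v\mid\cF_v]\le\delta$. To each such family $\chi$ one can associate a small potential $\Psi_\chi$ with the following properties.
\begin{enumerate}
\item[(a)] If $F$ depends only on the states in $D$ and $\chi_v\equiv0$ for all $v\in B_2(D)$, then
\[
\E_\nu\Big[F\prod_v(1-\chi_v)\Big]=\E_\nu\big[F\e^{\Psi_\chi}\big].
\]
In particular, this holds for $F=1$.
\item[(b)] If $\chi$ and $\chi'$ differ at $j$ vertices, then $|\Psi_\chi-\Psi_{\chi'}|\le2jd^{-10}$.
\item[(c)] For every $k$, there is a small potential within $n2^{-k}$ of $\Psi_\chi$ that can be evaluated in time $\mathrm{poly}(n)\,2^{O_d(k)}$.
\item[(d)] $\Psi_\chi$ is invariant under the permutations of colors that preserve the instance and $\chi$.
\end{enumerate}
\end{lemma}

Lemmas~\ref{lem:gaps}, \ref{lem:defects} and~\ref{lem:smoothing} are proved in Sections~\ref{sec:gaps}, \ref{sec:defects} and~\ref{sec:smoothing}, respectively.

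Take $\chi_v=\one[\sigma_v=*]$, which Lemma~\ref{lem:defects} allows, and write $\hat\nu=\nu^{\Psi_\chi}$. By Lemma~\ref{lem:smoothing}(a), the $\nu$-probability of having no blank is $\E_\nu\e^{\Psi_\chi}>0$. So a proper list coloring exists, and $\mu$ and $\mu^*$ are well defined.

\begin{corollary}\label{cor:transfer}
If $F\ge0$ depends only on the states in $B_1(T)$, then $\E_{\mu^*}F\le2^{|T|}\E_{\hat\nu}F$. If the vertices of $T$ are at pairwise distance at least $4$, then $\mu^*\big(\bigcap_{v\in T}\cB_v\big)\le(2\delta)^{|T|}$.
\end{corollary}

\begin{proof}
Let $\chi'$ be $\chi$ set to zero on $B_3(T)$. By Lemma~\ref{lem:smoothing}(a) and (b),
\[
\E_{\mu^*}F\le\frac{\E_\nu[F\prod_v(1-\chi'_v)]}{\E_\nu\e^{\Psi_\chi}}=\E_{\hat\nu}\big[F\e^{\Psi_{\chi'}-\Psi_\chi}\big]\le\e^{2d^{-6}|T|}\,\E_{\hat\nu}F.
\]
Changing the states in $B_2(v)$ changes a small potential by $o(1)$, so $\hat\nu(\cB_v\mid\cF_v)\le\delta$. The events $\cB_{v'}$ with $v'\in T\setminus\{v\}$ are $\cF_v$-measurable. Hence $\hat\nu(\bigcap_{v\in T}\cB_v)\le\delta^{|T|}$.
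\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marginal}]
Conditioning on the neighbors of $v$ gives $\mu(\sigma_v=c)\le\mu^*(\cB_v)+d^\zeta/\alpha_v\le1/2$.

For the algorithm, obtain $\chi'$ from $\chi$ by adding $\frac\delta2\one[\sigma_v=c]$ to $\chi_v$. Lemma~\ref{lem:smoothing} applies to $\chi'$ as well, and part (a) gives
\begin{equation}\label{eq:estimator}
1-\frac\delta2\,\mu(\sigma_v=c)=\frac{\E_\nu\prod_u(1-\chi'_u)}{\E_\nu\prod_u(1-\chi_u)}=\E_{\hat\nu}\,\e^{\Psi_{\chi'}-\Psi_\chi}.
\end{equation}
The last integrand is at most $2$ by part (b), and $\delta$ is a constant. So it suffices to sample from $\hat\nu$ and to evaluate the integrand, both with inverse polynomial error. By part (c) with $k=O_d(\ln(n/\eps))$, we may replace the two potentials by small potentials that can be evaluated in polynomial time.

It remains to sample from $\nu^\Psi$ for such a $\Psi$. Every positive probability involved is at least $\e^{-O_d(n)}$. By Lemma~\ref{lem:gaps}(a), the Glauber dynamics samples $\pi_\tau$ in polynomial time, starting from a greedy extension of $\tau$. By Lemma~\ref{lem:gaps}(b) and Proposition~\ref{prop:criterion}, the birth-death chain on $\tau$ mixes in polynomial time.

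To simulate the births, define for an open non-blank vertex $u$
\begin{equation}\label{eq:rho}
\rho_u=p\,\frac{(w\e^\Psi)(\sigma,S\setminus\{u\})}{(w\e^\Psi)(\sigma,S)}.
\end{equation}
By (R2), $\rho_u\le2$, and opening a vertex preserves positivity of the weight. Therefore
\begin{equation}\label{eq:rate}
r_{(u,c)}=p^{-1}\,\E_{\pi_\tau}\big[\one[\sigma_u=c]\,\rho_u\big].
\end{equation}
So, for each open $u$ and at rate $2/p$, we draw $\sigma\sim\pi_\tau$. If $\sigma_u\ne*$, we close $u$ with color $\sigma_u$ with probability $\rho_u/2$. A last draw from $\pi_\tau$ completes the sample. With high probability there are polynomially many draws, so inverse polynomial accuracy in each is enough.
\end{proof}

\subsection{Smoothing rare constraints (proof of Lemma~\ref{lem:smoothing})}\label{sec:smoothing}

Order the vertices. Call $T\subseteq V$ \emph{separated} if its vertices are at pairwise distance at least $3$. Let $N^-(T)$ consist of the vertices $u$ that are within distance $2$ of some $v\in T$ with $v>u$. We have
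\begin{equation}\label{eq:skeleton}
\prod_v(1-\chi_v)=\sum_{T\text{ separated}}F_T,\qquad\text{where }F_T=\prod_{v\in T}(-\chi_v)\prod_{u\in N^-(T)}(1-\chi_u).
\end{equation}
To see this, scan the vertices in decreasing order. If $u$ is within distance $2$ of a vertex already put in $T$, keep its factor. Otherwise expand the factor, and put $u$ in $T$ when the term $-\chi_u$ is chosen.

A \emph{polymer} is a nonempty separated set that is connected in $H^6$. Two polymers are compatible if their distance is at least $7$. A separated set $T$ splits uniquely into compatible polymers, and $F_T$ is the product of the corresponding $F_\gamma$. Define
\[
z_\gamma=\E_\nu[F_\gamma\mid\cF_\gamma].
\]
Each factor of $w$, including each constraint, depends on one closed neighborhood. So $z_\gamma$ depends only on the states in $B_4(\gamma)$. Conditioning on $\cF_v$ for each $v\in\gamma$ in turn gives
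\[
|z_\gamma|\le\E_\nu\Big[\prod_{v\in\gamma}\chi_v\,\Big|\,\cF_\gamma\Big]\le\delta^{|\gamma|}.
\]

If $\gamma'$ is compatible with $\gamma$, then $F_{\gamma'}$ and $z_{\gamma'}$ are $\cF_\gamma$-measurable. Under the hypothesis of (a), so is $F$, unless $F_\gamma\equiv0$. Inside an expectation we may therefore replace the factors $F_\gamma$ by $z_\gamma$ one at a time. Let $\Xi_U$ be the polymer partition function with weights $z_\gamma$, restricted to polymers contained in $U$. Then~\eqref{eq:skeleton} gives
\[
\E_\nu\Big[F\prod_v(1-\chi_v)\Big]=\E_\nu[F\,\Xi_V].
\]

At most $|\gamma|d^7(\e d^7)^k$ polymers of size $k$ are incompatible with $\gamma$. So, for every configuration of positive weight, Proposition~\ref{prop:KP} applies with $a(\gamma)=|\gamma|$ and $g(\gamma)=\frac12\sqrt d\,|\gamma|$. Put
\[
\phi_U=\sum_{U'\subseteq U}(-1)^{|U\setminus U'|}\ln\Xi_{U'},\qquad \Psi_\chi=\sum_U\phi_U=\ln\Xi_V.
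\]
This proves (a), and (d) is clear from the construction.

By M\"obius inversion, $\phi_U$ is the sum of $\Phi(\mathcal K)$ over the families $\mathcal K$ with union $U$. Hence $\phi_U=0$ unless $U$ is connected in $H^6$. Applying the last bound of Proposition~\ref{prop:KP} to a singleton in $U$ gives $|\phi_U|\le\delta^{|U|/2}$. The function $\phi_U$ depends only on the states in $B_4(U)$, and we extend it by zero to patterns that do not occur under $\nu$. For each vertex $u$,
\[
\sum_{U:\,u\in B_4(U)}|B_4(U)|\,\|\phi_U\|_\infty\le d^5\sum_{k\ge1}(\e d^7)^k\,d^5k\,\delta^{k/2}\le d^{-10}.
\]
Thus $\Psi_\chi$ is small. Changing $\chi_u$ affects $\phi_U$ only if $u\in B_2(U)$, so the same sum proves (b).

For (c), keep the terms with $|U|\le k$. The error is at most $n\sum_{j>k}(\e d^7\delta^{1/2})^j\le n2^{-k}$. There are $n2^{O_d(k)}$ such terms, and each can be computed by enumeration in time $2^{O_d(k)}$. \qed

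\section{Spectral independence in the relaxed model}\label{sec:gaps}

In this section we prove Lemma~\ref{lem:gaps}. Fix a small potential $\Psi$ and a partial coloring $\tau$ with open set $S$. Expectations are under $\pi_\tau$. For $v\in S$ with $\varphi(y_v)>0$, put
\[
t_v(j)=\varphi(y_v+j)/\varphi(y_v)\in[0,1],
\]
and put $t_v(j)=1$ if $\varphi(y_v)=0$. Let $\kappa=d^{-11\zeta}$, so that $\sqrt\kappa=o(p)$. We begin with estimates at one vertex.

\begin{lemma}\label{lem:single}
Let $v\in S$, and condition on all values except $\sigma_v$. Then every color has probability at most $2/b$, and
\begin{align}
\E\big[\one[\sigma_v=*]\,(1-t_v(2))\big]&=O(\kappa/d),\label{eq:first}\\
\E\Big[\one[\sigma_v=*]\Big((1-t_v(1))^2+|t_v(2)-t_v(1)^2|\Big)\Big]&=O(\kappa/d^2).\label{eq:second}
\end{align}
\end{lemma}

\begin{proof}
The potential changes conditional probabilities by a factor $1+o(1)$, so the first claim follows from (R1).

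Both expectations vanish unless $y_v\ge\ell-2$. In that case $Z_v\ge d^{-\zeta}(\ell-2)$, so $v$ is blank with probability $O(d^\zeta\varphi(y_v)/\ell)$. Write $\varphi_j=\varphi(y_v+j)$. The functions $\varphi$, $\varphi'$ and $\sqrt\varphi$ have Lipschitz constants $O(b/\ell)$, $O(b/\ell^2)$ and $O(\sqrt b/\ell)$, respectively. Hence
\begin{gather*}
\varphi_0(1-t_v(2))=O(b/\ell),\qquad \varphi_0(1-t_v(1))^2\le4(\sqrt{\varphi_0}-\sqrt{\varphi_1})^2=O(b/\ell^2),\\
\varphi_0|t_v(2)-t_v(1)^2|\le|\varphi_2-2\varphi_1+\varphi_0|+\varphi_0(1-t_v(1))^2=O(b/\ell^2).
\end{gather*}
Finally, $bd^\zeta/\ell^3=\kappa/d^2$ and $\ell\le d$.
\end{proof}

\subsection{The open vertices (proof of Lemma~\ref{lem:gaps}(a))}\label{sec:inner}

The Glauber dynamics for $\pi_\tau$ is irreducible. Every vertex with $\varphi(y_v)>0$ can be made blank. Every other open vertex has $|L_v|\ge n_v+2$, so the usual argument of recoloring one vertex at a time applies to these.

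Let $f_v=f-\E[f\mid\sigma_u,\ u\ne v]$ and $\cL f=\sum_{v\in S}f_v$. Then $\langle f,\cL f\rangle=\sum_v\|f_v\|^2=\sum_v\E\Var_vf$. It suffices to show
\begin{equation}\label{eq:bochner}
\|\cL f\|^2\ge(1-o(p))\sum_v\|f_v\|^2 .
\end{equation}
Put $\omega=2/b$. Let $\pi_v(c)$ be the conditional probability of the color $c$ at $v$ given the other values. Let $\sigma^{v\gets c}$ be $\sigma$ with $v$ recolored, and define $V_v(c)=\pi_v(c)f_v(\sigma^{v\gets c})$, which is read as $0$ if $c$ is unavailable.

\begin{lemma}\label{lem:pair}
For distinct $u,v\in S$, let $\omega_{uv}=\omega^2\one[u\sim v]+J_{uv}$. Then
\[
\langle f_u,f_v\rangle\ge\one[u\sim v]\;\E\sum_cV_u(c)V_v(c)-O(\omega_{uv})\big(\|f_u\|^2+\|f_v\|^2\big).
\]
\end{lemma}

Assume the lemma for the moment. Property (G2) for $H[S]$, applied to each color separately, gives
\[
\E\sum_c\sum_{(u,v):\,u\sim v}V_u(c)V_v(c)\ge-d^{1-\eta}\,\E\sum_{c}\sum_vV_v(c)^2\ge-d^{1-\eta}\omega\sum_v\|f_v\|^2 .
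\]
Summing Lemma~\ref{lem:pair} over ordered pairs therefore yields
\[
\|\cL f\|^2\ge\big(1-d^{1-\eta}\omega-O(d\omega^2+d^{-10})\big)\sum_v\|f_v\|^2 .
\]
Here $d^{1-\eta}\omega=2d^{-6\zeta}$ and $d\omega^2\le4d^{-12\zeta}$. This proves~\eqref{eq:bochner}.

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
Condition on all values except $(s,s')=(\sigma_u,\sigma_v)$. Their conditional law has the form
\[
m(s,s')=M^{-1}\mu_1(s)\mu_2(s')\big(1-\one[u\sim v,\ s=s'\ne*]\big)\e^{j(s,s')},\qquad |j|\le J_{uv}.
\]
Here $M$ is a normalizing constant, and $\mu_1,\mu_2$ are probability vectors that give each color mass at most $\omega$, by (R1). The marginals of $m$ are within a factor $2$ of $\mu_1$ and $\mu_2$. Below, norms and inner products are in $L^2(m)$.

For functions $h_1(s)$ and $h_2(s')$, define
\[
\mathsf D(h_1,h_2)=\one[u\sim v]\sum_{c\ne*}\mu_1(c)\mu_2(c)h_1(c)h_2(c).
\]
By Cauchy--Schwarz, $|\mathsf D(h_1,h_2)|=O(\omega\one[u\sim v])\|h_1\|\|h_2\|$. Also
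\[
M\langle h_1,h_2\rangle=\E_{\mu_1}h_1\cdot\E_{\mu_2}h_2-\mathsf D(h_1,h_2)+O(J_{uv})\|h_1\|\|h_2\|.
\]
Put $\varrho=\omega\one[u\sim v]+J_{uv}$, so $\varrho^2=O(\omega_{uv})$. Taking $h_1=h_2=1$ gives $M=1+O(\varrho)$. Taking $h_2=1$ shows that $\E_{\mu_1}h_1=O(\varrho)\|h_1\|$ whenever $h_1$ has $m$-mean zero, and similarly for $h_2$. So, for mean-zero $h_1$ and $h_2$,
\begin{equation}\label{eq:cov}
\langle h_1,h_2\rangle=-\mathsf D(h_1,h_2)+O(\omega_{uv})\|h_1\|\|h_2\|.
\end{equation}
In particular, $\|\E[h_1\mid s']\|=O(\varrho)\|h_1\|$ and $\|\E[h_2\mid s]\|=O(\varrho)\|h_2\|$.

Write $f=\mathrm{const}+h_1(s)+h_2(s')+h$, where $h_1,h_2$ have mean zero and $h$ is orthogonal to all functions of one coordinate. Then
\[
f_u=h_1-\E[h_1\mid s']+h,\qquad f_v=h_2-\E[h_2\mid s]+h.
\]
Thus $\|h_1\|^2\le2\|f_u\|^2$ and $\|h_2\|^2\le2\|f_v\|^2$. By~\eqref{eq:cov},
\begin{align}
\langle f_u,f_v\rangle&=\|h\|^2-\langle h_1,h_2\rangle+\big\langle\E[h_1\mid s'],\E[h_2\mid s]\big\rangle\nonumber\\
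&=\|h\|^2+\mathsf D(h_1,h_2)+O(\omega_{uv})\|h_1\|\|h_2\|.\label{eq:cross}
\end{align}
This settles the case $u\not\sim v$.

Suppose $u\sim v$, and let $K(s,s',c)=m(s,s')\,\pi_u(c\mid s')\,\pi_v(c\mid s)$. Then
\[
\E\sum_cV_u(c)V_v(c)=\sum_{s,s',c}K(s,s',c)\,f_u(c,s')\,f_v(s,c).
\]
We have $\sum_{s,s'}K(s,s',c)=(1+O(\omega))\mu_1(c)\mu_2(c)$. Since $\pi_u$ and $\pi_v$ give each color mass at most $\omega$, Cauchy--Schwarz gives
\[
\sum_{s,s',c}K(s,s',c)\,|g_1(c,s')|\,|g_2(s,c)|\le\omega\|g_1\|\|g_2\|\qquad\text{for all }g_1,g_2.
\]
Now use $\|f_u-h_1\|\le\|h\|+O(\omega)\|h_1\|$ and the same bound for $f_v-h_2$. We get
\begin{align*}
\E\sum_cV_u(c)V_v(c)&\le\mathsf D(h_1,h_2)+O(\omega^2)\|h_1\|\|h_2\|+O(\omega)\|h\|\big(\|h_1\|+\|h_2\|+\|h\|\big)\\
&\le\mathsf D(h_1,h_2)+\|h\|^2+O(\omega^2)\big(\|h_1\|^2+\|h_2\|^2\big).
\end{align*}
Compare this with~\eqref{eq:cross} and average over the conditioning.
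\end{proof}

\subsection{The closed vertices (proof of Lemma~\ref{lem:gaps}(b))}

Fix a vector $g$ indexed by pairs $(u,c)$. For $u\in S$, let $g_u=g_{(u,\sigma_u)}$, with $g_u=0$ if $u$ is blank. Put $\|g\|^2=\sum_u\E g_u^2$.

Recall $\rho_u$ from~\eqref{eq:rho}. Define $\rho_{uu'}$ in the same way for closing two non-blank vertices, with the factor $p^2$ in place of $p$. Let
\[
F=\sum_ug_u\rho_u,\qquad \Gamma=\sum_{u\ne u'}g_ug_{u'}(\rho_{uu'}-\rho_u\rho_{u'}).
\]
By~\eqref{eq:rate} and its analogue for $r_{xy}$, inequality~\eqref{eq:criterion} with $c=3/4$ reads
\begin{equation}\label{eq:target}
\Var F-\sum_u\E[g_u^2\rho_u^2]+\E\Gamma\le\frac p4\sum_u\E[g_u^2\rho_u].
\end{equation}
We estimate its terms in turn.

\paragraph{The diagonal terms.}
By (R2), $\rho_u=R_u\e^{\Delta_u}$, where
\[
R_u=\prod_{v\sim u,\ \sigma_v=*}t_v\big(\one[\sigma_u\notin L_v]\big)\in[0,1]
\]
and $\Delta_u$ is the change of $\Psi$ when $u$ is closed. We have $|\Delta_u|\le2d^{-10}$. Summing~\eqref{eq:first} over the neighbors of $u$ gives
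\begin{equation}\label{eq:near-one}
\E\big[\,|1-\rho_u|\ \big|\ \sigma_u=c\,\big]=O(\kappa).
\end{equation}
Hence both $\sum_u\E[g_u^2\rho_u^2]$ and $\sum_u\E[g_u^2\rho_u]$ equal $(1+O(\kappa))\|g\|^2$.

\paragraph{The variance.}
Write $F=F_0+F_1$, where $F_0=\sum_ug_u$ and $F_1=\sum_ug_u(\rho_u-1)$. Part (a) gives $\Var F_0\le(1+o(p))\|g\|^2$.

For $v\in S$, form $F_1^v$ from $F_1$ by dropping the summand $u=v$, the factor of $v$ in each $R_u$, and the terms of each $\Delta_u$ that come from sets $D\ni v$. Then $F_1^v$ does not depend on $\sigma_v$, and
\[
|F_1-F_1^v|\le|g_v||\rho_v-1|+2\cdot\one[\sigma_v=*](1-t_v(1))\sum_{u\sim v}|g_u|+O(1)\sum_{u\ne v}J_{uv}|g_u|.
\]
Square, take expectations and sum over $v$. The first term contributes $O(\kappa)\|g\|^2$ by~\eqref{eq:near-one}. The second contributes $O(\kappa/d^2)\cdot d^2\|g\|^2$ by~\eqref{eq:second} and Cauchy--Schwarz. The third contributes $O(d^{-20})\|g\|^2$.

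Since $\E\Var_vF_1\le\E(F_1-F_1^v)^2$, part (a) gives $\Var F_1=O(\kappa)\|g\|^2$. As $\sqrt\kappa=o(p)$, we conclude that
\[
\Var F\le(1+o(p))\|g\|^2 .
\]

\paragraph{The pair correction.}
We have $\rho_{uu'}=R_{uu'}\exp(\Delta_u+\Delta_{u'}+O(J_{uu'}))$, where $R_{uu'}$ is the product of the factors by which the weights of the blanks change. Only a common blank neighbor $v$ of $u$ and $u'$ can contribute different factors to $R_{uu'}$ and to $R_uR_{u'}$. By (R2), this happens in two cases.
\begin{itemize}
\item If $\sigma_u,\sigma_{u'}\notin L_v$, the factors are $t_v(2)$ and $t_v(1)^2$.
\item If $\sigma_u=\sigma_{u'}\in L_v$, the factors are $t_v(1)$ and $1$.
\end{itemize}
The second case is too large to bound in absolute value, but it has a favorable sign. Let
\[
\Gamma_0=-\sum_{v:\,\sigma_v=*}(1-t_v(1))\sum_{c\in L_v}\ \sum_{\substack{u\ne u'\in N(v)\cap S\\ \sigma_u=\sigma_{u'}=c}}g_u\rho_u\,g_{u'}\rho_{u'}.
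\]
The innermost sum is a square minus its diagonal terms. So, by~\eqref{eq:first},
\[
\E\Gamma_0\le4\sum_v\E\Big[\one[\sigma_v=*](1-t_v(1))\sum_{u\sim v}g_u^2\Big]=O(\kappa)\|g\|^2 .
\]
A pair $u,u'$ with at most one common neighbor contributes to $\Gamma-\Gamma_0$ at most
\[
O(|g_ug_{u'}|)\Big(J_{uu'}+\sum_{v\sim u,u'}\one[\sigma_v=*]\,|t_v(2)-t_v(1)^2|\Big)
\]
in absolute value. By~\eqref{eq:second}, these contributions have total expectation $O(\kappa)\|g\|^2$.

For the remaining pairs, the same bound holds with $1-t_v(2)$ in place of $|t_v(2)-t_v(1)^2|$. By (G1), each vertex is in at most one such pair, and such a pair has exactly two common neighbors. By~\eqref{eq:first}, these pairs contribute $O(\kappa/d)\|g\|^2$. Hence $\E\Gamma\le O(\kappa)\|g\|^2$.

Altogether, the left side of~\eqref{eq:target} is at most $o(p)\|g\|^2$, and the right side is $(\frac14-o(1))p\|g\|^2$. \qed

\section{Rarity of blanks in the relaxed model}\label{sec:defects}

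In this section we prove Lemma~\ref{lem:defects}. Here $\Psi=0$. The main point is that a boundary condition may bias the neighbors of $v$, but by convexity no bias helps them to cover the list of $v$.

\begin{lemma}\label{lem:lists}
Conditionally on any states outside $B_1(v)$, we have $|A_v|<\alpha_v$ with $\nu$-probability at most $\delta_1:=\exp(-d^{3/4})$.
\end{lemma}

\begin{proof}
Let $N'$ be the set of neighbors of $v$ that lie on no cycle of length at most $4$ through $v$. By (G1), it omits at most two neighbors. Condition further on the states of the omitted neighbors, on whether $v$ is open, and on the color of $v$ if it is closed. If $v$ is open, sum over its value, which produces the factor $Z_v\in[b,5d]$.

The set $N'$ is independent, and no vertex other than $v$ has two neighbors in $N'$. So, apart from $Z_v$, the weight is a product over $u\in N'$ of functions of the state of $u$. Let $P$ be the resulting product law on the states in $N'$. The true conditional law is at most $5d\cdot P$.

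Fix $u\in N'$. Let $\Pi$ be the product of the weights of its blank neighbors other than $v$, evaluated with $u$ open. It does not depend on the value of $u$. By the argument for (R1), the open states of $u$ have total weight at least $pb\,\Pi$. By (R2), the open and closed states with a given color $c$ have total weight at most $(p+1)\Pi$. Hence
\[
P(\sigma_u=c)\le2/(pb)=o(1).
\]
Let $\cC'$ be $\cC_v$ without the colors of the omitted neighbors. By independence and Jensen's inequality,
\[
\E_P|A_v|=\sum_{c\in\cC'}\prod_{u\in N'}\big(1-P(\sigma_u=c)\big)\ge|\cC'|\exp\Big(-\frac{3\deg_H(v)}{2|\cC'|}\Big)\ge2\alpha_v .
\]
Changing one neighbor changes $|A_v|$ by at most $1$. McDiarmid's inequality gives
\[
P(|A_v|<\alpha_v)\le\exp(-2\alpha_v^2/d)\le\exp(-d^{1-8\zeta})\le\delta_1/(5d).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:defects}]
All probabilities below are conditional on $\cF_v$. Lemma~\ref{lem:lists} applies to $v$ and to each of its neighbors. It remains to bound $P_k=\Pr[n_v=k]$ for $k>\ell$.

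For $u\sim v$, let $O_u$ be the event that $u$ is open and not blank. If $|A_u|\ge\alpha_u$, the available colors at $u$ have total weight at least $b$, which is at least the weight of a blank. Therefore
\[
\Pr[n_v=k,\ \sigma_u=*]\le\Pr[n_v=k,\ O_u]+\delta_1 .
\]
On $O_u$, closing $u$ multiplies the weight by $R_u/p$. The neighbors of $u$ lie in $B_2(v)$, so~\eqref{eq:first} shows that $R_u$ has mean $1-O(\kappa)\ge1/2$ given $S$ and $\sigma_u$. Hence $\Pr[n_v=k,\ O_u]\le2pP_{k-1}$. Summing over $u\sim v$,
\[
kP_k\le4pd\,P_{k-1}+d\delta_1 .
\]
Since $8pd\le\ell/4$, we have $P_k\le\frac12P_{k-1}+d\delta_1$ for all $k\ge\ell/4$. Iterating gives $P_k\le2^{-\ell/2}+2d\delta_1$ for $k>\ell$. Thus
\[
\Pr[\cB_v]\le\delta_1+d\,(2^{-\ell/2}+2d\delta_1)\le\delta/2.\qedhere
\]
\end{proof}

\section{Counting and sampling colorings}\label{sec:algorithms}

In this section we prove Theorem~\ref{thm:main}. For $q>3d$ it follows from~\cite{Jer95}. So let $G\in\cG(d,\eta)$ and
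\[
\frac{12\,d}{\zeta\ln d}\le q\le3d .
\]
With all lists equal to $[q]$ and all weights equal to $1$, this is an admissible instance. In the sampling part, $\mu$, $\mu^*$, $\hat\nu$, $\alpha_v$ and $\cB_v$ refer to this instance.

\subsection{Approximate counting}

Start with the instance on $G$ in which each vertex has $d$ private colors of its own. It has $d^n$ colorings. Add the colors of $[q]$ to the lists one at a time, and then delete the private colors one at a time. All weights are $1$, and every instance along the way is admissible.

Two consecutive instances differ in one color $c$ at one vertex $v$. The ratio of their numbers of colorings is one minus the marginal of $(v,c)$ in the larger instance. By Theorem~\ref{thm:marginal}, this ratio is at least $1/2$ and can be estimated. There are at most $4dn$ ratios. Estimating each with error and failure probability $\eps/(100dn)$ proves the counting part of Theorem~\ref{thm:main}.

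\subsection{Sampling by peeling colors}

Put $\theta=d^{-3\zeta/4}$, and let $I$ be the least integer with $2^{-I}\le\theta$. For $0\le i\le I$, let $q_i=\lceil q/2^i\rceil$ and $Q_i=\{1,\dots,q_i\}$. Then
\[
q_{i-1}\le2q_i,\qquad q_i/q\ge\theta/2,\qquad q_I/q\le2\theta,\qquad q_I\ge d^{1-\zeta}.
\]

We first describe an ideal process. It gradually reveals a hidden sample $\sigma\sim\mu$. Each vertex is also secretly \emph{shy} with probability $\theta$, independently of everything else. A \emph{query} $(u,c)$ asks whether $\sigma_u=c$ and $u$ is not shy. If the answer is yes, $u$ becomes \emph{pinned} to $c$.

Given the answers so far, the colors of the unpinned vertices follow the Gibbs distribution of a \emph{current instance}. Its graph is induced by the unpinned vertices. The list of $v$ consists of the colors not used by its pinned neighbors. The weight of $(v,c)$ is $\theta$ if this pair has been queried, and $1$ otherwise. A new query $(u,c)$ has answer yes with probability $1-\theta$ times the current marginal of $(u,c)$.

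The process has $I+1$ stages. Some vertices become \emph{protected}, and they remain so. A vertex is \emph{held} if it has a protected neighbor.
\begin{itemize}
\item \emph{Stage $i$, for $1\le i\le I$.} Protect every unpinned vertex with more than $\zeta q_i\ln d$ unpinned neighbors. Then, for each $c\in Q_{i-1}\setminus Q_i$, query $(u,c)$ for every $u$ that is neither pinned nor held.
\item \emph{Stage $I+1$.} Protect every unpinned vertex whose current list size minus its number of unpinned neighbors is less than $d^{1-\zeta}$. Then reveal and pin, one at a time, all remaining vertices that are not held.
\end{itemize}

\begin{lemma}\label{lem:invariant}
The current instance is admissible at all times.
\end{lemma}

\begin{proof}
The weights are at least $\theta\ge d^{-\zeta}$. The list and the degree of a vertex do not change once it is protected, so it keeps satisfying Definition~\ref{def:admissible}.

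During stage $i\le I$, no vertex is pinned to a color in $Q_i$. So an unprotected vertex has a list containing $Q_i$, and its degree is at most $\zeta q_i\ln d$. During stage $I+1$, list size minus degree never decreases. So it stays at least $d^{1-\zeta}$ at every unprotected vertex.
\end{proof}

\begin{lemma}\label{lem:shatter}
With probability at least $1-\eps/2$, at the end of the ideal process every connected component of unpinned vertices has size $O_d(\ln(n/\eps))$.
\end{lemma}

\begin{proof}[Proof of the sampling part of Theorem~\ref{thm:main}]
The ideal process makes at most $(q+1)n$ random choices, and the law of each is determined by marginals of the current instance. By Lemma~\ref{lem:invariant} and Theorem~\ref{thm:marginal}, we can simulate the process in polynomial time with total variation error $\eps/2$.

The final instance is a product over its components. If they are as small as in Lemma~\ref{lem:shatter}, sample each one by enumeration, in time $(n/\eps)^{O_d(1)}$. Otherwise stop with an arbitrary output. The total error is at most $\eps$.
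\end{proof}

\subsection{The remaining components are small (proof of Lemma~\ref{lem:shatter})}

Call a vertex $v$ \emph{typical} if it satisfies the following conditions.
\begin{enumerate}
\item For every $0\le i\le I$, at most $4dq_i/q$ of its neighbors have a color in $Q_i$.
\item At most $2\theta d$ of its neighbors are shy.
\item $|A_v|\ge\alpha_v$.
\end{enumerate}
These conditions depend only on $\sigma$ and on the set of shy vertices.

\begin{lemma}\label{lem:atypical}
If the vertices of $T$ are at pairwise distance at least $4$, then they are all atypical with probability at most $\exp(-d^{1/3}|T|)$.
\end{lemma}

\begin{proof}
Realize $\sigma$ as the first coordinate of $(\sigma,S)\sim\mu^*$. Let $Y_{v,i}$ be the number of closed neighbors of $v$ with a color in $Q_i$. Since $\ell\le dq_i/q$, an atypical vertex satisfies one of $I+3$ events: it satisfies $\cB_v$, or it has more than $2\theta d$ shy neighbors, or $Y_{v,i}\ge3dq_i/q$ for some $0\le i\le I$.

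We claim that a given one of these events holds at all vertices of a set $T'\subseteq T$ with probability at most $\exp(-\frac12\sqrt d\,|T'|)$. For $\cB_v$ this is Corollary~\ref{cor:transfer}. For shy neighbors it is the Chernoff bound, as the neighborhoods are disjoint.

For the last type, put $Y=\sum_{v\in T'}Y_{v,i}$ and $\bar Y=|T'|dq_i/q$. By Lemma~\ref{lem:smoothing}(d), $\hat\nu$ is symmetric in the colors, so $\E_{\hat\nu}Y\le\bar Y$. For $0\le t\le1/2$, let $\E_t$ and $\Var_t$ refer to $\hat\nu$ tilted by $\e^{tY}$.

The tilt multiplies $r_x$ by some $k_x\in[1,2]$, and it multiplies $r_{xy}$ by $k_xk_y$. Apply Lemma~\ref{lem:gaps}(b) to the vector $(k_xg_x)$. It shows that the tilted weight satisfies~\eqref{eq:criterion} with $c=1/2$. Since $Y$ counts the elements of $\tau$ in a fixed set, Proposition~\ref{prop:criterion} gives
\[
\frac{\mathrm d}{\mathrm dt}\E_tY=\Var_tY\le2\,\E_tY .
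\]
Hence $\E_tY\le\e^{2t}\bar Y$, and integrating gives $\ln\E_{\hat\nu}\e^{Y/2}\le(\e-1)\bar Y/2\le\bar Y$. By Markov's inequality and Corollary~\ref{cor:transfer},
\[
\mu^*(Y\ge3\bar Y)\le2^{|T'|}\e^{-\bar Y/2}.
\]
This proves the claim, because $\bar Y\ge\theta d|T'|/2$.

There are $(I+3)^{|T|}$ ways to assign an event to each vertex of $T$. In each assignment, some event is used at least $|T|/(I+3)$ times. The lemma follows since $I=O(\ln d)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shatter}]
Suppose that $v$ is typical and that none of its neighbors was held in a stage before $i$. At the start of stage $i$, every unpinned neighbor of $v$ is then shy or has a color in $Q_{i-1}$. If $i\le I$, the number of such neighbors is at most
\[
4dq_{i-1}/q+2\theta d\le12\,dq_i/q\le\zeta q_i\ln d .
\]
If $i=I+1$, their number is at most $10\theta d=10d^{1-3\zeta/4}$. The current list of $v$ contains $A_v$, whose size is at least $\frac13q\e^{-2d/q}\ge d^{1-\zeta/2}$. In neither case does $v$ become protected in stage $i$.

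So a newly protected vertex is atypical, or it is within distance $2$ of a vertex protected in an earlier stage. Every vertex that is unpinned at the end is held. It is therefore within distance $r=2I+1$ of an atypical vertex.

Suppose that a component of unpinned vertices has at least $kd^{3r+1}$ vertices. Take a maximal subset of it with pairwise distances greater than $3r$ in $G$. This subset has at least $k$ vertices and is connected in $G^{6r+1}$, so it contains a connected $k$-set. For each vertex of that set, choose an atypical vertex within distance $r$. The chosen vertices are at pairwise distance greater than $r\ge4$.

The number of possible choices is at most $n(\e d^{6r+2})^kd^{(r+1)k}=n\exp(O(k\ln^2d))$. By Lemma~\ref{lem:atypical}, such a component exists with probability at most $n\e^{-k}$. Take $k=\lceil\ln(2n/\eps)\rceil$.
\end{proof}

\end{document}
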